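# Learning Boolean formulas of size $s$ in time $2^{s^{1/3+o(1)}}$ by repeated subsampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that De Morgan formulas of size $s$ can be learned with membership queries, under any product distribution, in time $2^{s^{1/3+o(1)}}$. The previous bound, $2^{\widetilde O(\sqrt s)}$, comes from quantum formula evaluation and is trivial from quadratic size on. For formulas over the full binary basis, and for unrestricted branching programs, we obtain time $2^{\widetilde O(\sqrt s)}$. Subexponential learning thus reaches the exponents of the lower bounds of Håstad and Nečiporuk. Our algorithm adapts the row-and-column subsampling of Gilyén, Lloyd and Tang [GLT18] to a truth table with many axes. Its queries are non-adaptive, and for constant accuracy the same bounds hold for agnostic learning.

## 1 Introduction

The fastest known method for learning Boolean formulas is a by-product of quantum computing. A De Morgan formula with $s$ leaves can be evaluated with $O(\sqrt s)$ quantum queries [ACR+10, Rei11]. It is therefore approximated by a polynomial of degree $O(\sqrt s)$, and fitting such a polynomial in $n$ variables takes time $n^{O(\sqrt s)}$. The method extends to formulas with more general leaves [KKL+20], but it cannot improve on the square root, because the parity of $\sqrt s$ bits has a formula of size $O(s)$.

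Lower bounds go further. They reach size $n^{3-o(1)}$ for De Morgan formulas [Hås98, Tal14], and $n^{2-o(1)}$ for formulas over the full binary basis and for branching programs [Neč66]. Pseudorandom generators with the corresponding seed lengths $s^{1/3+o(1)}$ and $s^{1/2+o(1)}$ are known [IMZ19]. Whether learning algorithms can attain these exponents has remained open. The general conversion of natural proofs into learners [CIKK16] enlarges the circuit polynomially, so it does not apply to these fixed polynomial bounds; see [Kar24] for other limits of such conversions. Near these sizes, earlier work gives only bounds of the form $2^{n-n^\delta}$: for compressing a given truth table [CKK+15, KRT17], and for learning the classes covered by Nečiporuk's method [ST17]. In this work we attain both exponents.

The setting is as follows. The learner receives samples from an unknown product distribution $\mu$ on $\{\pm1\}^n$ and may query a function $f:\{\pm1\}^n\to\{\pm1\}$. It must output a program $h$, with no access to $f$, for which $\mathrm{err}(h)=\Pr_{x\sim\mu}[h(x)\ne f(x)]$ is small. The time to evaluate $h$ is included in all our bounds. For $f$ of size $s\ge n$ and inverse-polynomial error, the results are these.

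| Model | Earlier time | This work |
|---|---|---|
| De Morgan formulas | $2^{\widetilde O(\sqrt s)}$ [Rei11] | $2^{s^{1/3+o(1)}}$ |
| Full-basis formulas, branching programs | $2^{n-n^\delta}$ for $s\le n^{1.99}$ [ST17] | $2^{\widetilde O(\sqrt s)}$ |
| Nondeterministic branching programs, span programs | $2^{n-n^\delta}$ for $s\le n^{1.49}$ [ST17] | $2^{\widetilde O(s^{2/3})}$ |

The earlier algorithms work under arbitrary distributions, and ours does not. To our knowledge, however, they were also the fastest available with membership queries under the uniform distribution. For example, De Morgan formulas of size $n^2$, where polynomial fitting gives nothing, can now be learned in time $2^{n^{2/3+o(1)}}$.

## 2 The algorithm

Let $X=\{\pm1\}^n$. For real functions on $X$ we write $\langle u,v\rangle=\mathbb E_{x\sim\mu}[u(x)v(x)]$ and $\|u\|^2=\langle u,u\rangle$, and we identify functions that agree on the support of $\mu$. Logarithms are binary, and $1/\varepsilon\ge2$ is an integer.

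We split the variables into $t$ blocks, possibly empty, and write $x=(x_1,\dots,x_t)$, where $x_i\in X_i$ has distribution $\mu_i$. An *$i$-line* of $u$ is a function on $X_i$ obtained by fixing all the other blocks. Inner products of functions on $X_i$ are taken under $\mu_i$.

Each block has a *dictionary* $\mathcal C_i$. This is a list of $N\ge2$ functions $X_i\to\{\pm1\}$, any of which can be evaluated from its index in time $\mathrm{poly}(n,\log N)$. Let $K_i$ be the convex set of functions whose $i$-lines all lie in the convex hull $\mathrm{conv}\,\mathcal C_i$, and let $\Pi_i$ be the nearest-point projection onto $K_i$. Put
$$d_i(u)=\|u-\Pi_iu\|,\qquad \Delta(u)=\sum_{i=1}^t d_i(u).$$
A formula shrinks when most of its variables are fixed, so $\Delta$ will be small for dictionaries consisting of small circuits.

Our starting point is the regression algorithm of [GLT18], which builds on [FKV04, Tan19]. It length-square samples the rows of a matrix, which preserves the Gram matrix, and then does the same to the columns. It solves a problem on the small matrix that remains. Finally it converts the solution back into an implicitly described vector, whose entries are computed on demand.

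We treat the truth table of $f$ as an array with $t$ axes and subsample all of them, which leaves a grid of $m^t$ entries. To evaluate the hypothesis, we convert back one axis at a time, by regressing each line on the dictionary. For De Morgan formulas $\log N$ is about $s/t^2$. If $m$ is polynomial, the cost is about $2^{t+s/t^2}$, and we choose $t\approx s^{1/3}$.

The difficulty is that conversion amplifies errors, as it does in [GLT18]. Losing even a factor of two per axis would force $m=2^{\Omega(t)}$, and the cost $2^{t^2+s/t^2}$ would bring back the square root. We therefore replace the pseudoinverse by least squares over the convex hull of the dictionary. This needs a sample of size only logarithmic in $N$, and the errors of successive conversions add up without being multiplied.

**Theorem 1 (Correctness).** *Given $u:X\to[-6,6]$, Algorithm 1 describes a function $\tilde u:X\to[-1,1]$ such that, for every fixed $v:X\to\mathbb R$,*
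$$\big(\mathbb E\|\tilde u-v\|^2\big)^{1/2}\le\|u-v\|+2\Delta(v)+\varepsilon .$$

**Theorem 2 (Complexity).** *Running Algorithm 1, and evaluating $\tilde u$ at a point, each take time $N\,(nt\log N/\varepsilon)^{O(t)}$. The queries are non-adaptive, and evaluation makes no queries.*

Suitable blocks and dictionaries give our main result. The models are defined in Section 4.

**Theorem 3 (Learning).** *Let $2\le n\le s$. Let $\mathcal G$ be the class of functions of size at most $s$ in one of the following models, with $E$ as indicated:*

- *(a) De Morgan formulas, with $E=s^{1/3}\,2^{O(\sqrt{\log(s/\varepsilon)})}$;*
- *(b) formulas over the full binary basis, or deterministic branching programs, with $E=O(\sqrt s\,\log(s/\varepsilon))$;*
- *(c) nondeterministic branching programs, or span programs over $\mathbb F_2$, with $E=O(s^{2/3}\log(s/\varepsilon))$.*

*Let $f:X\to\{\pm1\}$ be arbitrary and let $\mathrm{opt}=\min_{g\in\mathcal G}\mathrm{err}(g)$. From samples of $\mu$ and non-adaptive queries to $f$ one can find, with probability at least $1-\eta$, a hypothesis $h$ with*

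1. *$\mathrm{err}(h)\le5\,\mathrm{opt}+\varepsilon$, in time $2^{E}\,\mathrm{polylog}(1/\eta)$;*
2. *$\mathrm{err}(h)\le\mathrm{opt}+\varepsilon$, in time $2^{O(E/\varepsilon)}\,\mathrm{polylog}(1/\eta)$.*

*In particular, the first algorithm learns every $f\in\mathcal G$ to error $\varepsilon$.*

Several ingredients are classical. Regression over a convex hull from few samples goes back to [LBW96, JN00], and we solve it by the Frank–Wolfe iteration [FW56]. Decoding axis by axis is familiar from tensor product codes, as in [GGR11], although our dictionaries have neither linearity nor a useful minimum distance. The dictionaries come from the arguments of [Neč66, IMZ19, Tal14]. What is new is the reconstruction in Theorem 1, its agnostic version, and their use to turn those arguments into learners.

For a sample $S=(a_1,\dots,a_m)$ from $X_i$, write $\langle y,y'\rangle_S=\frac1m\sum_jy_jy'_j$ and $\|y\|_S^2=\langle y,y\rangle_S$. In these expressions a function on $X_i$ stands for its vector of values on $S$.

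> **Algorithm 1. Reconstruction from a sampled grid**
>
> **Input:** Query access to $u:X\to[-6,6]$, blocks, dictionaries, and $\varepsilon$.
>
> **Goal:** Evaluate an approximation $\tilde u$ without further queries.
>
> 1. **Parameters:** Set $\alpha=\varepsilon^2/(10t^2)$ and $m=\lceil2\alpha^{-2}\ln(2N^2/\alpha)\rceil$.
> 2. **Sample each axis:** For each $i\in[t]$, draw $S_i=(a^i_1,\dots,a^i_m)$ independently from $\mu_i$.
> 3. **Query the grid:** Set $Y_0(j_1,\dots,j_t)=u(a^1_{j_1},\dots,a^t_{j_t})$ for all $j\in[m]^t$.
> 4. **Output:** The samples and the array $Y_0$.
>
> **Conversion $\Lambda_i(y)$ of $y\in[-6,6]^m$:** Let $z$ be the first member of $\mathcal C_i$. While some $c\in\mathcal C_i$ has $\langle y-z,c-z\rangle_{S_i}>\alpha$, take the first such $c$ and replace $z$ by $z+\frac\alpha4(c-z)$. Return $z$, a function on all of $X_i$, as a convex combination of dictionary members.
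>
> **Evaluating $\tilde u(x)$:** For $i=1,\dots,t$ and all $j_{>i}\in[m]^{t-i}$, compute
> $$Y_i(x_{\le i},j_{>i})=\Lambda_i\big(Y_{i-1}(x_{<i},\,\cdot\,,j_{>i})\big)(x_i).$$
> Return $\tilde u(x)=Y_t(x)$.

Each stage of the evaluation replaces one sampled axis by the actual block of $x$. The intermediate arrays need not resemble any formula. The conversion must therefore be analysed for arbitrary inputs $y$, including inputs that depend on the sample.

## 3 Correctness of Algorithm 1

It suffices to show that one conversion moves a line almost no further from any point of $\mathrm{conv}\,\mathcal C_i$. We prove this first, and then sum over the axes. The last subsection gives the preprocessing used for agnostic learning.

### 3.1 Converting a sampled line

Fix a block and omit its index from $\mathcal C_i$, $S_i$ and $\Lambda_i$. In this subsection $\alpha\in(0,1)$ is arbitrary, and $m$ is determined by $\alpha$ as in Algorithm 1.

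Let $A$ be the matrix with entries $A_{xc}=\sqrt{\mu_i(x)}\,c(x)$, for $x\in X_i$ and $c\in\mathcal C$. Its length-square distribution on rows is exactly $\mu_i$, and the rescaled sample of rows is $R_{jc}=c(a_j)/\sqrt m$. Where [GLT18] compares $R^TR$ with $A^TA$ in operator norm, we need only an entrywise comparison.

**Lemma 4 (Sampling the Gram matrix).** *With probability at least $1-\alpha$,*
$$|\langle z,c\rangle_S-\langle z,c\rangle|\le\alpha\qquad\text{for all }z,c\in\mathrm{conv}\,\mathcal C.\tag{1}$$

*Proof.* Each entry of $R^TR$ is an average of $m$ independent signs, and its mean is the corresponding entry of $A^TA$. By Hoeffding's inequality it deviates by more than $\alpha$ with probability at most $2e^{-m\alpha^2/2}\le\alpha/N^2$. A union bound gives (1) for $z,c\in\mathcal C$, and bilinearity extends it to the convex hull. ∎

We call $S$ *good* if (1) holds.

**Lemma 5 (Conversion does not amplify errors).** *The conversion stops after at most $196/\alpha^2$ updates. If $S$ is good, then for every $y\in[-6,6]^m$ and every $c\in\mathrm{conv}\,\mathcal C$,*
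$$\|\Lambda(y)-c\|^2\le\|y-c\|_S^2+6\alpha .$$

*Proof.* Initially $\|y-z\|_S^2\le49$. An update changes this quantity by
$$-\tfrac\alpha2\langle y-z,c-z\rangle_S+\tfrac{\alpha^2}{16}\|c-z\|_S^2<-\tfrac{\alpha^2}2+\tfrac{\alpha^2}4,$$
which bounds the number of updates.

Now let $z=\Lambda(y)$. The stopping condition is affine in $c$, so
$$\langle y-z,c-z\rangle_S\le\alpha\qquad\text{for all }c\in\mathrm{conv}\,\mathcal C.\tag{2}$$
Hence
$$\|y-c\|_S^2=\|y-z\|_S^2+\|z-c\|_S^2-2\langle y-z,c-z\rangle_S\ge\|z-c\|_S^2-2\alpha .$$
Expanding the square and applying (1) gives $\|z-c\|^2\le\|z-c\|_S^2+4\alpha$. ∎

### 3.2 Adding the errors of all axes

*Proof of Theorem 1.* Independently of the samples, draw $x\sim\mu$ and a uniform $j\in[m]^t$. For $0\le i\le t$ define
$$x^{(i)}=(x_1,\dots,x_i,a^{i+1}_{j_{i+1}},\dots,a^t_{j_t}),\qquad W_i=Y_i(x_{\le i},j_{>i}).$$
Write $\|Z\|_2=(\mathbb EZ^2)^{1/2}$, with the expectation over $x$, $j$ and the samples. Since $\mu$ is a product distribution, every $x^{(i)}$ has distribution $\mu$. Put $e_i=\|W_i-v(x^{(i)})\|_2$. Then $e_0=\|u-v\|$, and $e_t$ is the quantity to be bounded.

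Fix $i\ge1$ and let $w=\Pi_iv$. Condition on all the samples, on $x_{<i}$ and on $j_{>i}$. This fixes the vector $y=Y_{i-1}(x_{<i},\cdot,j_{>i})$. It also fixes the $i$-line $c\in\mathrm{conv}\,\mathcal C_i$ of $w$ that passes through $x^{(i-1)}$ and $x^{(i)}$. The conditional second moments of $W_{i-1}-w(x^{(i-1)})$ and $W_i-w(x^{(i)})$ are, respectively,
$$\|y-c\|_{S_i}^2\qquad\text{and}\qquad\|\Lambda_i(y)-c\|^2 .$$
If $S_i$ is good, Lemma 5 compares them. Otherwise the second is at most $4$, and this case has probability at most $\alpha$. Therefore
$$\|W_i-w(x^{(i)})\|_2^2\le\|W_{i-1}-w(x^{(i-1)})\|_2^2+10\alpha .$$
Both $(v-w)(x^{(i)})$ and $(v-w)(x^{(i-1)})$ have norm $d_i(v)$. Two applications of the triangle inequality now give
$$e_i\le e_{i-1}+2d_i(v)+\sqrt{10\alpha}.$$
Sum over $i$ and use $t\sqrt{10\alpha}=\varepsilon$. Finally, $\tilde u$ takes values in $[-1,1]$ because every member of $\mathrm{conv}\,\mathcal C_t$ does. ∎

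### 3.3 Preprocessing an arbitrary target

Applying Theorem 1 directly to $f$ will give error $5\,\mathrm{opt}+\varepsilon$. To remove the factor $5$, we first simulate queries to a function $u$ that correlates well with $f$ and has small $\Delta(u)$.

The projection $\Pi_i$ acts separately on each $i$-line, projecting it onto $\mathrm{conv}\,\mathcal C_i$. Let $\widetilde\Pi_i$ be its sampled version: draw one sample $S$, and replace every $i$-line $y$ by $\Lambda_i(y|_S)$.

**Lemma 6 (Sampled projection).** *For every fixed $v:X\to[-6,6]$ we have $\mathbb E\|\widetilde\Pi_iv-\Pi_iv\|^2\le25\alpha$.*

*Proof.* It suffices to treat one line $y$. Let $c$ be its projection and let $z=\Lambda_i(y|_S)$. By Lemma 4 and Hoeffding's inequality, except with probability $2\alpha$, the sample is good and $|\langle y,c'\rangle_S-\langle y,c'\rangle|\le6\alpha$ for all $c'\in\mathrm{conv}\,\mathcal C_i$. In that event (2) implies $\langle y-z,c-z\rangle\le\alpha+12\alpha+2\alpha$. Since $c$ is the projection of $y$, we also have $\langle y-c,z-c\rangle\le0$. Adding these inequalities gives $\|z-c\|^2\le15\alpha$. The exceptional event contributes at most $8\alpha$. ∎

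We use the following bound for Nesterov's method with inexact steps.

**Theorem 7** ([SLB11, Proposition 2], smooth case). *Let $\Phi$ be a convex function on a Euclidean space, with $L$-Lipschitz gradient and a minimiser $u^*$. Let $u_0=v_0=0$ and*
$$u_k=v_{k-1}-\tfrac1L\nabla\Phi(v_{k-1})+\xi_k,\qquad v_k=u_k+\tfrac{k-1}{k+2}(u_k-u_{k-1}).$$
*Then, for arbitrary errors $\xi_k$,*
$$\Phi(u_T)-\Phi(u^*)\le\frac{2L}{(T+1)^2}\Big(\|u^*\|+2\sum_{k=1}^Tk\|\xi_k\|\Big)^2 .$$

**Lemma 8 (Agnostic reconstruction).** *In time $N(nt\log N/\varepsilon)^{O(t/\varepsilon)}$, using non-adaptive queries to $f:X\to\{\pm1\}$, one can describe a function $\tilde u:X\to[-1,1]$ such that*
$$\mathbb E\langle f,\tilde u\rangle\ge\langle f,g\rangle-4\varepsilon\qquad\text{for every fixed }g\text{ with }\Delta(g)\le\varepsilon/t .$$
*The function $\tilde u$ can be evaluated as in Theorem 2.*

*Proof.* Consider
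$$\Phi(u)=-\langle f,u\rangle+\frac t\varepsilon\sum_{i=1}^td_i(u)^2 .$$
Each $d_i^2/2$ is convex, with $1$-Lipschitz gradient $u-\Pi_iu$. So $\nabla\Phi$ is $L$-Lipschitz for $L=2t^2/\varepsilon$, and
$$v-\tfrac1L\nabla\Phi(v)=\tfrac1Lf+\tfrac1t\sum_i\Pi_iv .$$
The sets $K_i$ are bounded, so $\Phi$ has a minimiser $u^*$. It is a fixed point of the displayed map, and hence $\|u^*\|\le2$.

Run the iteration of Theorem 7 for $T=6t/\varepsilon$ rounds, with
$$u_k=\tfrac1Lf+\tfrac1t\sum_i\widetilde\Pi_iv_{k-1}.$$
Use fresh samples in each round, with parameter $\alpha'=(5T(T+1))^{-2}$ in place of $\alpha$. We have $|u_k|\le2$ and $|v_k|\le6$ pointwise. Lemma 6 therefore gives $(\mathbb E\|\xi_k\|^2)^{1/2}\le5\sqrt{\alpha'}$, so $2\sum_kk\|\xi_k\|$ has root mean square at most $1$. By Theorem 7,
$$\mathbb E\,\Phi(u_T)\le\Phi(g)+\frac{18L}{T^2}=\Phi(g)+\varepsilon\le-\langle f,g\rangle+2\varepsilon .$$
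Since $2d\le\frac t\varepsilon d^2+\frac\varepsilon t$ for every real $d$, it follows that
$$\mathbb E\big[\langle f,u_T\rangle-2\Delta(u_T)\big]\ge-\mathbb E\,\Phi(u_T)-\varepsilon\ge\langle f,g\rangle-3\varepsilon .$$
Now apply Algorithm 1 to $u_T$, with new samples. Given $u_T$, Theorem 1 with $v=u_T$ bounds the expectation of $\|\tilde u-u_T\|$ by $2\Delta(u_T)+\varepsilon$. As $\|f\|=1$, the stated inequality follows.

The iterates are never written out. Let $m'=\mathrm{poly}(t,\log N,1/\varepsilon)$ be the sample size for $\alpha'$. One value of $u_k$ requires one value of $f$, $t$ conversions, and at most $2tm'$ values of $u_{k-1}$ and $u_{k-2}$. A query to $u_T$ is thus answered by a recursion with $(2tm')^{O(T)}$ nodes, whose query points depend only on the samples. The cost of a conversion is bounded at the start of Section 4, and this gives the stated time. ∎

## 4 Complexity of Algorithm 1

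*Proof of Theorem 2.* The algorithm makes $m^t$ queries, where $m=\mathrm{poly}(t,\log N,1/\varepsilon)$. An evaluation performs $\sum_{i=1}^tm^{t-i}\le m^t$ conversions. By Lemma 5, each scans the dictionary $O(\alpha^{-2})$ times, and so costs $N\cdot\mathrm{poly}(n,t,\log N,1/\varepsilon)$. Since $1/\alpha$ is an integer, a conversion returns rational values with $O(\alpha^{-2}\log(1/\alpha))$ bits, whatever its input. For the inputs $f$ and $u_T$ that we use, all arithmetic is therefore exact and on numbers of polynomial length. ∎

It remains to make $t$ and $\log N$ small together. We say that blocks and dictionaries *fit* $g$ if $\Delta(g)\le\varepsilon/t$. Suppose that $g$ is Boolean and that a $\mu$-random $i$-line of $g$ lies outside $\mathcal C_i$ with probability $\beta_i$. Replacing those lines by any dictionary member shows that
$$d_i(g)\le2\sqrt{\beta_i}.\tag{3}$$

### 4.1 Dictionaries for De Morgan formulas

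A De Morgan formula is a binary tree of AND and OR gates with literals at the leaves. Its size is the number of leaves. In this subsection $\mu$ is uniform. A *$p$-random restriction* $\rho$ leaves each variable free independently with probability $p$, and gives the other variables uniform values.

Shrinkage in expectation is not enough for us, because the failure probabilities of all $t$ blocks must be small. High-probability shrinkage with an $s^{o(1)}$ loss was introduced in [IMZ19]. We derive the form we need from the following theorem, using the spectral argument of Tal [Tal14].

**Theorem 9** ([Rei11, BBC+01], with standard error reduction). *There is a constant $C_0\ge1$ with the following property. For every De Morgan formula $\phi$ of size at most $\ell$ and every integer $k\ge1$, some real polynomial of degree at most $C_0k\sqrt\ell$ is within $2^{-k}$ of $\phi$ at every point of $X$.*

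**Lemma 10 (Degree after restriction, after [Tal14]).** *Let $d\ge1$ be an integer.*

1. *A Boolean function of degree at most $d$ has a circuit with $O(d4^d)$ binary gates.*
2. *If $\phi$ has a De Morgan formula of size at most $\ell$, and $8C_0p\sqrt\ell\le2^{-d}$, then $\Pr_\rho[\deg(\phi|_\rho)>d]\le2^{-d^2}$.*

*Proof.* Let $\psi$ be Boolean of degree at most $d$. As a multilinear polynomial in the $0/1$ versions of its variables, it has integer coefficients. Its Fourier coefficients are therefore of the form $k_U/2^d$ with integers $k_U$. Parseval's identity gives $\sum_U|k_U|\le\sum_Uk_U^2=4^d$. Thus $\psi$ is a majority, without ties, of at most $4^d$ signed parities of at most $d$ variables. Majority has circuits of linear size, which proves the first claim.

For the second claim put $D=C_0\sqrt\ell$. By Theorem 9 and Parseval's identity, $\sum_{|U|>kD}\hat\phi(U)^2\le4^{-k}$ for all integers $k\ge0$. Let $J$ be the set of free variables. For $r\ge1$, the expected Fourier weight of $\phi|_\rho$ at level $r$ is
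$$\sum_U\hat\phi(U)^2\Pr\big[|U\cap J|=r\big]\le\sum_U\hat\phi(U)^2\frac{(p|U|)^r}{r!}\le(pD)^r\sum_{k\ge0}4^{-k}\frac{(k+1)^r}{r!}.$$
The last step groups the sets by $kD<|U|\le(k+1)D$. The final sum is at most $\sum_k\binom{k+r}r4^{-k}=(4/3)^{r+1}\le2^r$.

If $\phi|_\rho$ has degree exactly $r$, then its weight at level $r$ is at least $4^{-r}$, by the first paragraph. Markov's inequality gives
$$\Pr[\deg(\phi|_\rho)=r]\le(8pD)^r\le2^{-dr}.$$
Summing over $r>d$ completes the proof. ∎

We apply this to the pieces of a standard decomposition, also used in [IMZ19, Tal14].

**Lemma 11 (Cutting a formula).** *Let $\ell\ge2$. A formula of size at most $s$ can be cut into at most $2s/\ell+1$ pieces. Each piece has fewer than $2\ell$ original leaves, and at most two special leaves that receive the outputs of other pieces.*

*Proof.* Work from the leaves to the root, joining at each gate the unfinished pieces of its two children. Finish the current piece if it has at least $\ell$ original leaves, or has two special leaves, or contains the root. Replace each finished piece by a special leaf. An unfinished piece has fewer than $\ell$ original leaves and at most one special leaf, so finished pieces obey the stated bounds.

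At most $s/\ell$ pieces have $\ell$ or more original leaves. The pieces form a tree, and if there is more than one, every leaf of this tree is of that kind. Pieces with two children are fewer than the leaves of this tree. Only the root piece can be of neither kind. ∎

**Lemma 12 (Random blocks fit).** *There are $t$ and $\sigma$, depending only on $s$ and $\varepsilon$ and both at most $s^{1/3}2^{O(\sqrt{\log(s/\varepsilon)})}$, with the following property. Assign each variable independently to a uniformly random one of $t$ blocks. Let $\mathcal C_i$ list all circuits with at most $\sigma$ binary gates over the constants and the variables of block $i$. Then every fixed De Morgan formula $g$ of size at most $s$ is fitted with probability at least $1/2$.*

*Proof.* For an integer $d$ to be chosen, set
$$\ell=\lceil s^{2/3}\rceil,\qquad t=\big\lceil2^{d+3}C_0\sqrt{2\ell}\,\big\rceil=O(2^ds^{1/3}).$$
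Lemma 11 cuts $g$ into at most $3s^{1/3}$ pieces. Fixing the special leaves of each piece in all possible ways gives at most $12s^{1/3}$ functions. Each is constant or has a formula of size less than $2\ell$.

For each $i$, choosing the partition and then a uniform $i$-line is a $(1/t)$-random restriction. By Lemma 10, all these functions then have degree at most $d$, except with probability
$$\beta=12s^{1/3}2^{-d^2}.$$
When they do, each restricted piece is computed by at most four circuits of size $O(d4^d)$, together with a selector controlled by its special leaves. The line of $g$ then has a circuit of size $\sigma=O(d4^ds^{1/3})$.

By (3) and Jensen's inequality, $\mathbb E\,\Delta(g)\le2t\sqrt\beta$. Since $t^2\sqrt\beta=O(s^{5/6}2^{2d-d^2/2})$, some $d=O(\sqrt{\log(s/\varepsilon)})$ makes this expectation at most $\varepsilon/(2t)$. Markov's inequality finishes the proof. ∎

For these dictionaries $\log N=O(\sigma\log(n+\sigma))$.

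### 4.2 Dictionaries from Nečiporuk's method

In the remaining models, size is the number of occurrences of variables. We describe each model, and what is left of it when variables are fixed so that at most $k$ occurrences remain, where $1\le k\le s$.

- A *full-basis formula* may use any binary gates, and its occurrences are its leaves. Propagating constants leaves a formula with at most $k$ leaves, or a constant. This takes $O(k\log s)$ bits to describe.
- A *deterministic branching program* is an acyclic graph whose inner nodes each test one variable, with no restriction on order or repetition. Bypassing the nodes that test fixed variables leaves at most $k$ inner nodes. Again $O(k\log s)$ bits suffice.
- A *nondeterministic branching program* is a directed graph in which some edges carry literals. It accepts if the sink is reachable from the source without using a false literal. We keep the source, the sink, and the $k$ remaining labelled edges with their endpoints. We also record which of these vertices reach which others through the other usable edges. This takes $O(k^2+k\log s)$ bits.
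- A *span program* over $\mathbb F_2$ [KW93] is a list of vectors labelled by literals. It accepts if the vectors with true literals span a given target. We delete the vectors fixed to false and take the quotient by those fixed to true. The remaining vectors and the target span a space of dimension at most $k+1$, so $O(k^2+k\log s)$ bits suffice.

In each case the function can be evaluated from its description in polynomial time.

**Lemma 13 (Interval blocks fit).** *Let $g$ have size at most $s$ in one of these models. There is a partition of the variables into $t\le s/k+1$ intervals for which $\Delta(g)=0$. Here $\mathcal C_i$ lists the functions that use the last variable of interval $i$ to select one of two functions with descriptions as above.*

*Proof.* Scan the variables in order, and end an interval as soon as it accounts for more than $k$ occurrences. This produces at most $s/k+1$ intervals. Fixing the last variable of an interval, and all variables outside it, leaves at most $k$ occurrences. Hence every $i$-line of $g$ lies in $\mathcal C_i$. ∎

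The learner does not know this partition, but there are at most $n^{s/k}$ candidates, and it tries them all. In case (b) we take $k=\lceil\sqrt s\rceil$, and in case (c) we take $k=\lceil s^{1/3}\rceil$.

### 4.3 Producing the hypothesis

*Proof of Theorem 3.* We prove the bounds with $O(\varepsilon)$ in place of $\varepsilon$, which suffices after rescaling. In case (a), assume for now that $\mu$ is uniform. Let $g\in\mathcal G$ attain $\mathrm{opt}$, and suppose that the blocks and dictionaries fit $g$.

For the first bound, run Algorithm 1 on $f$ and let $h=\mathrm{sign}(\tilde u)$. A point where $h\ne g$ has $|\tilde u-g|\ge1$, and $\|f-g\|=2\sqrt{\mathrm{opt}}$. Theorem 1 with $v=g$ therefore gives
$$\mathbb E\,\mathrm{err}(h)\le\mathrm{opt}+(2\sqrt{\mathrm{opt}}+3\varepsilon)^2\le5\,\mathrm{opt}+21\varepsilon .$$

For the second bound, take $\tilde u$ from Lemma 8 and let $h=\mathrm{sign}(\tilde u-\theta)$, with $\theta$ uniform in $[-1,1]$. Then $\mathbb E_\theta h=\tilde u$, so
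$$\mathbb E\,\mathrm{err}(h)=\tfrac12\big(1-\mathbb E\langle f,\tilde u\rangle\big)\le\mathrm{opt}+2\varepsilon .$$
Rounding $\theta$ to a multiple of $\varepsilon$ adds at most $\varepsilon$.

By Markov's inequality, a random variable in $[0,1]$ is at most its mean plus $\varepsilon$ with probability at least $\varepsilon/2$. We make $O(\varepsilon^{-1}\log(2/\eta))$ independent runs. In case (a) each run uses a fresh random partition, and in cases (b) and (c) we make this many runs for every candidate partition. We estimate the error of every resulting hypothesis to within $\varepsilon$ on fresh examples, and return the best. This succeeds with probability at least $1-\eta/2$. Substituting the parameters of Lemmas 12 and 13 into Theorem 2 and Lemma 8 gives the stated times.

It remains to allow a general product distribution in case (a). From samples, with failure probability at most $\eta/2$, approximate each of the $n$ biases to within $\varepsilon/n$ by a $b$-bit number in $(0,1)$, where $b=O(\log(n/\varepsilon))$. The resulting product distribution $\mu'$ is within $\varepsilon$ of $\mu$ in total variation. It is the image of the uniform distribution on $nb$ bits under a map $\pi$ that compares each group of $b$ bits with a constant. Such a comparison, and its negation, have De Morgan formulas of size at most $b$. Hence $g\circ\pi$ has size at most $sb$.

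In each run, learn $f\circ\pi$ under the uniform distribution, obtaining $h'$. For every variable and each of its two values, fix an independent uniformly random $b$-bit preimage. Let $h(x)$ be the value of $h'$ on the preimages selected by $x$. For $x\sim\mu'$ the selected string is uniform, so the expected error of $h$ under $\mu'$ equals the error of $h'$. Passing between $\mu'$ and $\mu$ changes each error by at most $\varepsilon$. We then select among the runs as before. The factor $b$ is absorbed in the bound on $E$. ∎

## 5 Discussion

We have shown that a function can be reconstructed from a small grid whenever its lines have short descriptions. This turns the shrinkage method and Nečiporuk's method into learning algorithms with no loss in the exponent. For every fixed $\delta>0$, De Morgan formulas of size $n^{3-\delta}$ are learnable in time $2^{n^{1-\Omega(\delta)}}$, and so are full-basis formulas and branching programs of size $n^{2-\delta}$.

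We do not prove that these exponents are optimal, but improving them would have consequences for lower bounds. A learner for De Morgan formulas running in time $2^{s^{1/3-\delta}}$ would approximate formulas of size $n^{3+\delta}$ by programs of size $2^{o(n)}$. Random functions have no such approximations. This would give a randomised natural property [RR97] against formulas of supercubic size, which is beyond the reach of Håstad's argument.

Our method needs both the queries and the independence of the blocks. For comparison, statistical query algorithms require time $2^{\Omega(\sqrt s)}$ when $s\le n^2$, already for parities [Kea98]. We leave open whether the factor $2^{O(\sqrt{\log(s/\varepsilon)})}$ can be made polylogarithmic, and whether error $\mathrm{opt}+\varepsilon$ can be reached without the factor $1/\varepsilon$ in the exponent.
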